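\documentclass[a4paper, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\bx{\mathbf{x}}
\newcommand\hn{\mathsf{n}}
\newcommand\hm{\mathsf{m}}
\newcommand\eps{\varepsilon}
\newcommand\mf[1]{\mathfrak{#1}}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\Ht{ht}
\renewcommand\Re{\operatorname{Re}}

\title{On quartic del Pezzo surfaces containing a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

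\begin{document}

\subjclass[2020]{Primary 11D45; Secondary 11G50, 14G05, 37A17}
\keywords{Manin's conjecture, del Pezzo surface, height zeta function, Poisson summation, closed orbits}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, a secondary term and a power saving, for all smooth quartic del Pezzo surfaces over $\Q$ of Picard rank two that contain a rational line.
\end{abstract}

\maketitle

\section{Introduction}

Del Pezzo surfaces have been a testing ground for Manin's conjecture from the beginning. Let $X$ be a smooth del Pezzo surface over $\Q$ of degree at least three and of Picard rank $\rho$, and suppose that it has a rational point. Write $N_X(B)$ for the number of rational points of anticanonical height at most $B$ that lie on none of its lines. The conjecture \cite{FMT, Pey95} predicts that
\begin{equation}\label{eq:manin}
N_X(B) \sim c\, B (\log B)^{\rho-1},
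\end{equation}
with an explicit constant $c>0$.

In degree at least six the surface is toric, and \eqref{eq:manin} is a theorem of Batyrev and Tschinkel \cite{BT}. In degree five it is known for the split surface, by de la Bret\`eche \cite{Bre} (see \cite{BD} for number fields), and for certain non-split surfaces with a conic bundle structure \cite{BF, HBL}.

Much less is known in degree four, where $X$ is an intersection of two quadrics in $\PP^4$. The conjecture has been established for a single surface, of Picard rank five, by de la Bret\`eche and Browning \cite{BB}; see \cite{Tan} for a recent account. Browning and Sofos \cite{BS} obtained the predicted order of magnitude whenever $X$ contains a conic defined over $\Q$. Both results rest on the conic bundle structure. Without it, the best upper bound is Salberger's $N_X(B)\ll B^{3/2+\eps}$ \cite{Sal}, which Glas and Hochfilzer \cite{GH} improved to $B^{5/4+\eps}$ under a hypothesis on ranks of elliptic curves.

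In this article we consider surfaces containing a line defined over $\Q$. Such a surface has Picard rank two exactly when the quintic discriminant of its pencil of quadrics is irreducible. This is the generic case, and the surface then has no conic bundle structure over $\Q$. An example is
\[ 2x_0x_4+2x_1x_3+x_2^2 = x_0x_3+x_1x_2+x_4^2 = 0. \]
We fix any norm on $\R^5$, and let $H(x)$ be the norm of a primitive integer vector representing $x\in\PP^4(\Q)$.

\begin{thm}\label{thm:count}
There is an absolute constant $\delta>0$ with the following property. Let $X\subset\PP^4$ be a smooth quartic del Pezzo surface over $\Q$ of Picard rank two which contains a line defined over $\Q$. Then
\[ N_X(B) = c\,B\log B + c'B + O\big(B^{1-\delta}\big), \]
where $c>0$ is the constant predicted by Peyre. The number $c'$ and the implied constant depend only on $X$ and on the norm.
\end{thm}

The constant $c$ is written out in \eqref{eq:constant}. To our knowledge, this is the first case of \eqref{eq:manin} for a smooth quartic del Pezzo surface without a conic bundle, and the first asymptotic formula with a power saving for a smooth del Pezzo surface of degree at most five over $\Q$. We have not computed $\delta$, which comes out very small. The proof uses the irreducibility of the discriminant in several places, and it says nothing about surfaces without a rational line.

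We deduce Theorem \ref{thm:count} from the following result on the height zeta function $Z(s):=\sum_x H(x)^{-s}$, in which $x$ runs over the rational points off the lines.

\begin{thm}\label{thm:zeta}
Let $X$ be as above. The series $Z(s)$ converges for $\Re s>1$. For some absolute $\delta>0$, the function $(s-1)^2Z(s)$ continues holomorphically to $\Re s>1-\delta$ and has polynomial growth in vertical strips there. Its value at $s=1$ is $c$.
\end{thm}

Dynamical methods have been applied to Manin's conjecture for compactifications of groups and homogeneous spaces \cite{GMO, GO, TTT}. Our surfaces have finite automorphism groups, so these results do not apply. The groups that we use act on torsors over the surface instead.

Let us describe the argument in a simplified form. The surface is the blow-up of $\PP^2$ in a closed point $(1:\theta:\theta^2)$, where $K=\Q(\theta)$ is a quintic field. A primitive vector $\bx\in\Z^3$ has height about $B=|\bx|^3/N$, where $N$ is the norm of the ideal $\mf n=(x_1-\theta x_0,\,x_2-\theta x_1)$. All sizes of $N$ up to $|\bx|^2$ contribute to the main term, but counting lattice points for each $\mf n$ can only reach $N\le|\bx|^{3/2}$. Poisson summation in $\bx$ leads to a divisor sum of the shape
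\[ \sum_{\mathbf k\in\Z^3,\ |\mathbf k|\le N/|\bx|} \#\big\{\mf n \mid k_0+k_1\theta+k_2\theta^2 \,:\, \Nm\mf n\approx N\big\}. \]
We switch to the complementary divisor and apply Poisson summation once more. What remains is a count of rational points on the \emph{same} surface, now of height $BU^2$ and with weight $U^{-1}$, where
\[ U = N^3/|\bx|^5. \]
For $U<1$, an upper bound for this count therefore yields an asymptotic formula for the original one. In the actual proof the three steps are a single application of Poisson summation on $K^2$.

For $U>1$ we contract the rational line instead. This gives a quintic del Pezzo surface, whose points are the orbits of $\PGL_2(\Q)$ on $K\setminus\Q$. Averaging over a fundamental domain, as in \cite{Bha}, turns the count into integrals of incomplete Eisenstein series over closed $\SL_2(\R)$-orbits in a Hilbert modular quotient. For large $U$ these can be evaluated by counting lattice points. At $U\approx1$ both methods just fail, and here we use the effective equidistribution theorem of Einsiedler, Margulis and Venkatesh \cite{EMV}.

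\section{Preliminaries}

Throughout, $\eps>0$ is arbitrarily small, $\delta>0$ is a small absolute constant and $A$ is a large one. All three may change from line to line. Implied constants may depend on $X$, on the norm and on $\eps$. A function of real and $p$-adic variables is called smooth if it is $C^\infty$ in the former and locally constant in the latter. We write $\|w\|$ for the $C^A$-norm of a function $w$.

For a place $v$ of $\Q$ we extend $|\cdot|_v$ to $\overline{\Q}_v$. The norm $\|\cdot\|_v$ of a vector is the Hermitian norm for $v=\infty$ and the maximum norm otherwise. For a quintic field $K$ with ring of integers $\OO$, an element $t$ of $K_v:=K\otimes\Q_v$ has five conjugates $t_1,\dots,t_5$, and we put $|t|:=\prod_i|t_i|_v$. The adele rings are $\A$ and $\A_K$, and $\A_K^1$ is the group of ideles of norm one. Positive real numbers act on adeles through the archimedean component only.

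\subsection{The surface and its heights}\label{sec:heights}

Let $E$ be the rational line, and let $D=E_1+\dots+E_5$ be the sum of the lines meeting it. The $E_i$ are conjugate, since the Picard rank is two. Contracting them gives $\PP^2$, and we choose coordinates in which $E$ becomes the conic
\[ Q(\bx):=x_0x_2-x_1^2=0 \]
and $E_i$ becomes the point $P_i:=(1,\theta_i,\theta_i^2)$. Here $\theta$ is an algebraic integer generating a quintic field $K$. The embedding $X\subset\PP^4$ is given by a basis $F=(F_0,\dots,F_4)$ of the cubic forms vanishing at the $P_i$.

Some Galois automorphism permutes the $E_i$ cyclically. It moves each of the fifteen lines other than $E$ in an orbit of length five. At most two lines pass through any point, so these lines have no rational points. Hence $X(\Q)=\PP^2(\Q)$, we have $\det(\bx,P_i,P_j)\ne0$ for rational $\bx\neq0$ and $i\neq j$, and the set to be counted is
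\[ X^\circ:=X(\Q)\setminus E(\Q). \]

We fix a finite set $S$ of places, containing $\infty$, $2$ and the primes dividing the discriminant of $\theta$. We take it so large that all constructions of \S\S\ref{sec:heights}--\ref{sec:quintic} extend, with the same properties, over the ring of $S$-integers. Put
\[ n_v(x):=\log\frac{\|\bx\|_v^3}{\|F(\bx)\|_v}, \qquad m_v(x):=\log\frac{\|F(\bx)\|_v}{\|\bx\|_v\,|Q(\bx)|_v}. \]
These are local heights for $D$ and $E$, attached to smooth metrics. They are bounded below, and non-negative for $v\notin S$. Moreover
\begin{equation}\label{eq:nv}
e^{-n_v(x)}\asymp\min_i\|\bx\wedge P_i\|_v/\|\bx\|_v,
\end{equation}
with equality for $v\notin S$. Let $H_2(x):=\prod_v\|\bx\|_v$ and $H_4(x):=\prod_v\|F(\bx)\|_v$. For $x\in X^\circ$ we set
\[ \hn(x):=\sum_v n_v(x)=\log\frac{H_2(x)^3}{H_4(x)},\qquad \hm(x):=\sum_v m_v(x)=\log\frac{H_4(x)}{H_2(x)}. \]
Thus $H_4=e^{(\hn+3\hm)/2}$ and $H_2\ll H_4$ on $X^\circ$. The given height is $H=\omega H_4$, where $\omega$ is a positive Lipschitz function on $X(\R)$. Following Peyre \cite{Pey21}, we shall fix the sizes of $\hn$ and $\hm$ separately.

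\subsection{Nagata's action}

Define $\pi:K\to\Q^3$ by $\pi(\xi):=\sum_i\xi_iP_i$, and let $W$ be its kernel. Any two conjugates $u_i,u_j$ form a system of coordinates on $W$. For $z=(c,d)\in K^2$, regarded as a point of ten-dimensional affine space over $\Q$, put
\[ \bx(z):=\Nm(c)\,\pi(d/c),\qquad f(z):=\Nm(c)^2F(\pi(d/c)). \]
Let $\cG$ be the algebraic group of triples $(t,\lambda,u)\in K^\times\times\Q^\times\times W$, acting by
\[ (c,d)\mapsto\big(tc,\ t(\lambda d+uc)\big). \]
This multiplies $\bx(z)$ by $\Nm(t)\lambda$ and $f(z)$ by $\Nm(t)^2\lambda^3$. The action of $W$ is Nagata's, and the next lemma is a form of its well-known relation with blow-ups \cite{Muk, CT, DG}.

\begin{lemma}\label{lem:torsor}
The maps $\bx$ and $f$ are polynomial, and $f(c,d)=0$ if $c=0$ or $d\in Wc$. The complement of $\cP:=\{f\ne0\}$ has codimension two. On $\cP$ we have $\bx(z)\ne0$, and $z\mapsto[f(z)]$ makes $\cP$ a $\cG$-torsor over $X$.
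\end{lemma}

\begin{proof}
We may pass to a splitting field. Since $F(P_i)=0$, the cubic forms $F(\pi(\xi))$ contain no monomial $\xi_i^3$. Hence $f$ is a combination of the monomials $d_i^2d_jc_j(c_kc_lc_r)^2$ and $d_id_jd_kc_ic_jc_k(c_lc_r)^2$, where $\{i,j,k,l,r\}=\{1,\dots,5\}$. In particular $f$ vanishes as soon as two of the $c_i$ do. It clearly vanishes for $d\in Wc$.

By symmetry it remains to consider the open set $c_2c_3c_4c_5\ne0$. There are unique $t_2,\dots,t_5$ and $u$ which move a point of this set to one with $c_2=\dots=c_5=1$ and $d_4=d_5=0$. Then
\[ \bx(z)=d_1P_1+c_1(d_2P_2+d_3P_3),\qquad f(z)=F(\bx(z))/c_1, \]
and what is left of the group sends $(c_1,d_1,d_2,d_3)$ to $(t_1c_1,t_1\lambda d_1,\lambda d_2,\lambda d_3)$. This is the standard toric presentation of the blow-up of $\PP^2$ at $P_1$. The map $f$ vanishes exactly where $(c_1,d_1)=0$, where $(d_2,d_3)=0$, and above $P_2,\dots,P_5$. We thus obtain a torsor over $X\setminus(E_2\cup\dots\cup E_5)$.
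\end{proof}

Torsors under $\cG$ are trivial over fields and local rings. So $X(k)$ is the set of $\cG(k)$-orbits on $\cP(k)$ for $k=\Q_v$, and for $k=\Z_p$ with $p\notin S$.

On $\Q_v$ and $K_v$ we use the measures that are self-dual for the standard additive characters, and we define $du$ on $W(\Q_v)$ by $d\xi=du\,d\pi(\xi)$. As in Tate's thesis, let $d^\times t=\zeta_{K,p}(1)\,dt/|t|$ and $d^\times\lambda=\zeta_p(1)\,d\lambda/|\lambda|$ at a prime $p$, with no such factor at infinity. Sets on which the norm is fixed carry the quotient of these measures by $d\log|t|$ and $d\log|\lambda|$. Then $W(\A)/W$ has volume one, and $\A_K^1/K^\times$ has volume $\varrho:=\operatorname{Res}_{s=1}\zeta_K(s)$. The measure $dg:=d^\times t\,d^\times\lambda\,du$ on $\cG$ is right invariant, and gives $\cG(\Z_p)$ volume one for $p\notin S$.

\subsection{The quintic del Pezzo surface}\label{sec:quintic}

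Contracting $E$ gives a quintic del Pezzo surface $Y$ with a rational point $y_0$, and $X^\circ=Y(\Q)\setminus\{y_0\}$. For $v\in S$, the distance between $x$ and $y_0$ in $Y(\Q_v)$ is $\asymp e^{-m_v(x)}$. For $p\notin S$, the largest power of $p$ modulo which they are congruent is $e^{m_p(x)}$.

The five conic bundles of $Y$ are permuted like the $E_i$. Therefore \cite{Sko} the surface $Y$ is the quotient of
\[ \cR:=\{\xi\in\operatorname{Res}_{K/\Q}\PP^1 : \text{no three of }\xi_1,\dots,\xi_5\text{ coincide}\} \]
by the free action of $\PGL_2$, and its ten lines are given by $\xi_i=\xi_j$. Over any field, each point of $Y$ lifts to $\cR$, because a conic with a divisor of degree five is split. The same then holds over $\Z_p$ for $p\notin S$. We have $\cR(\Q)=K\setminus\Q$, and we fix $\vartheta\in\cR(\Q)$ above $y_0$.

The anticanonical embedding $Y\subset\PP^5$ is given by a vector $G(z)$ of polynomials in $z\in K^2$. They have degree two in each conjugate $z_i$, they satisfy $G(gz)=(\det g)^5G(z)$ for $g\in\GL_2$, and they have no common zero above $\cR$. For $\xi=[z]$ above $x$ put
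\[ H_5(x):=\prod_v\|G(z)\|_v,\qquad \Delta_v(\xi):=\frac{\prod_i\|z_i\|_v^2}{\|G(z)\|_v}. \]
For $p\notin S$ the number $\Delta_p(\xi)$ is a non-negative power of $p$, and it equals one exactly when $\xi\in\cR(\Z_p)$. Since $-K_Y$ pulls back to $-K_X+E$, there is a smooth function $\ell$ on $X(\Q_S):=\prod_{v\in S}X(\Q_v)$ such that
\begin{equation}\label{eq:H5}
\log H_5(x)=\tfrac12\big(\hn(x)+5\hm(x)\big)+\ell(x).
\end{equation}

For $g\in\GL_2(\A_K)$ and $\xi=[z]\in\PP^1(K)$ we define
\[ h(g,\xi):=|\det g|^{-1}\prod_v\prod_i\|(gz)_i\|_v^2. \]
If $g\in\GL_2(\A)$ and $\xi\in\cR(\Q)$ lies above $x$, then
\begin{equation}\label{eq:hH5}
h(g,\xi)=H_5(x)\prod_v\Delta_v(g_v\xi).
\end{equation}

\subsection{Closed orbits and incomplete Eisenstein series}

Let $\Lambda\subset K^2$ be an $\OO$-lattice. For $g\in\SL_2(K_\infty)$ and $\xi=[z]$ put
\[ h_\Lambda(g,\xi):=\frac{\prod_i\|(gz)_i\|_\infty^2}{\Nm(\mf c)^2\,[\OO^2:\Lambda]}, \]
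where $\mf c$ is the smallest fractional ideal with $z\in\mf c\Lambda$, and the index is understood in the generalised sense. This is $h(gg_\Lambda,\xi)$, for any finite adelic $g_\Lambda$ that takes $\Lambda$ to $\OO^2$. We write
\[ \Ht(g\Lambda):=\max\big(1,\ \max_\xi h_\Lambda(g,\xi)^{-1}\big). \]

\begin{lemma}\label{lem:packing}
Let $g\in\GL_2(\A_K)$. Then $h(g,\xi)h(g,\xi')\ge1$ for $\xi\ne\xi'$, and
\[ \#\{\xi\in\PP^1(K):h(g,\xi)\le U\}\ll1+U\qquad\text{for all }U>0. \]
\end{lemma}

\begin{proof}
The first claim is the product formula for $\det(z,z')$. For the second, $g$ determines an $\OO$-lattice in $K_\infty^2\cong\R^{10}$, which we scale to covolume one. By the finiteness of the class number and the unit theorem, each $\xi$ to be counted is represented by a lattice vector of length $O(U^{1/10})$. If there are two such $\xi$, then some ball of radius $O(U^{1/10})$ contains ten linearly independent lattice vectors. It then contains only $O(U)$ lattice vectors.
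\end{proof}

Let $\Gamma_\Lambda$ be the stabiliser of $\Lambda$ in $\SL_2(\Q)$, and $V_\Lambda$ its covolume in $\SL_2(\R)$. By strong approximation, $V_\Lambda^{-1}$ is proportional to the product of the volumes of the stabilisers in the groups $\SL_2(\Q_p)$. No compact subgroup of $\SL_2(\Q_p)$ has larger volume than $\SL_2(\Z_p)$, so $V_\Lambda\gg1$. Let $\mu_\Lambda$ be the invariant probability measure on $\SL_2(\R)/\Gamma_\Lambda$.

\begin{lemma}\label{lem:cusp}
We have $\mu_\Lambda\{g:\Ht(g\Lambda)>\Omega\}\ll\Omega^{-1/20}$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
We use the contraction argument of \cite{EMM}. Fix a diagonal matrix $a\in\SL_2(\R)$ so large that
\[ \int_{\mathrm{SO}_2}\|akz\|^{-1/2}\,dk\le\tfrac12\|z\|^{-1/2}\qquad\text{for all } z\in\mathbb{C}^2\setminus\{0\}, \]
and let $\mathcal A$ be the operator which averages a function of $g$ over the points $akg$. H\"older's inequality gives $\mathcal Ah_\Lambda(\cdot,\xi)^{-1/20}\le\frac12h_\Lambda(\cdot,\xi)^{-1/20}$ for each $\xi$. If $\Ht(g\Lambda)$ is large, then by Lemma \ref{lem:packing} it is attained by the same $\xi$ at all the points $akg$. Hence $\varphi(g):=\Ht(g\Lambda)^{1/20}$ satisfies $\mathcal A\varphi\le\frac12\varphi+O(1)$, and so $\limsup_j\mathcal A^j\varphi\ll1$ pointwise. By invariance,
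\[ \int\min(\varphi,\Omega^{1/20})\,d\mu_\Lambda\le\int\min(\mathcal A^j\varphi,\Omega^{1/20})\,d\mu_\Lambda. \]
Letting $j\to\infty$, we see that the left-hand side is $O(1)$.
\end{proof}

The following result is \cite[Theorem 1.3]{EMV}.

\begin{thm}\label{thm:EMV}
Let $\mathbf G$ be the group of real points of a semisimple $\Q$-group, and $\Gamma$ a congruence subgroup. Let $\mathbf H\subset\mathbf G$ be connected, semisimple and without compact factors, and assume that its Lie algebra has trivial centraliser in that of $\mathbf G$. There are $\delta,d>0$, depending only on $\mathbf G$ and $\mathbf H$, and $V_0$, depending also on $\Gamma$, with the following property. For every closed orbit $\mathbf Hy\subset\mathbf G/\Gamma$ and every $V\ge V_0$ there is a subgroup $\mathbf H\subset\mathbf S\subset\mathbf G$ such that $\mathbf Sy$ is closed, has volume at most $V$, and
\[ \Big|\int\varphi\,d\mu_{\mathbf Hy}-\int\varphi\,d\mu_{\mathbf Sy}\Big|\le V^{-\delta}\mathcal S_d(\varphi)\qquad\text{for all }\varphi\in C_c^\infty(\mathbf G/\Gamma). \]
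Here $\mu_{\mathbf Hy}$ and $\mu_{\mathbf Sy}$ are the invariant probability measures, and $\mathcal S_d$ is an $L^2$-Sobolev norm of degree $d$, weighted by a power of the height in the cusp.
\end{thm}

Let $\phi$ be a smooth function on $\PP^1(K_\infty)\times(0,\infty)$, supported in a fixed compact set. For $U>0$ we form the incomplete Eisenstein series
\[ \cE(g;\Lambda,U):=\sum_{\xi\in\PP^1(K)}\phi\Big(g\xi,\ \frac{h_\Lambda(g,\xi)}U\Big). \]

\begin{lemma}\label{lem:eisenstein}
Assume that $\int_0^\infty\phi(\xi,h)\,dh=0$ for all $\xi$. Then
\[ \int\cE(g;\Lambda,U)\,d\mu_\Lambda(g)\ll\|\phi\|\,V_\Lambda^{-\delta}\min\big(U^\delta,U^{1-\delta}\big). \]
\end{lemma}

\begin{proof}
We may assume that $\|\phi\|=1$. It suffices to prove the two bounds
\begin{equation}\label{eq:two}
\min\big(U^\delta,U^{1-\delta}\big)\qquad\text{and}\qquad V_\Lambda^{-\delta}(U+U^{-1})^A,
\end{equation}
since a suitable weighted geometric mean of them gives the claim. By Lemma \ref{lem:packing}, the function $\cE$ and its derivatives are $O(1+U)$, and $\cE$ vanishes unless $\Ht(g\Lambda)\ll U+U^{-1}$. It also vanishes unless $\Ht(g\Lambda)\gg U^{-1}$. For $U\le1$ the first bound thus follows from Lemma \ref{lem:cusp}.

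Choose a smooth function $\chi$ on $\prod_{w\mid\infty}(K_w^2\setminus\{0\})$, where $w$ runs over the infinite places of $K$, with $\sum_{\eta\in\OO^\times}\chi(\eta z)=1$. We take it invariant under positive real scalars, and supported where all $\|z_i\|$ are comparable. Then
\[ \phi^*(z):=\chi(z)\,\phi\Big([z],\prod_i\|z_i\|^2\Big) \]
lies in $C_c^\infty(K_\infty^2)$. Integrating along rays shows that $\int\phi^*(z)\,dz=0$. Let $\Lambda'$ be the lattice $g\Lambda$, scaled to have the covolume of $\OO^2$. M\"obius inversion gives
\[ \cE(g;\Lambda,U)=\sum_{\mf b}\sum_{\mf a}\mu(\mf a)\sum_{z\in\mf{ab}\Lambda'}\phi^*\big((U\Nm\mf b^2)^{-1/10}z\big), \]
where $\mf b$ runs over representatives of the ideal classes and $\mf a$ over integral ideals. Suppose that $\Ht(g\Lambda)\le\Omega$. The lattice $\mf{ab}\Lambda'$ has covolume $\asymp\Nm\mf a^2$ and first minimum $\gg(\Nm\mf a^2/\Omega)^{1/10}$. The inner sum is therefore empty unless $\Nm\mf a^2\ll U\Omega$, and comparison with the integral bounds it by $O(\Omega^A(U/\Nm\mf a^2)^{9/10})$. Hence $\cE\ll\Omega^AU^{9/10}$. For $U\ge1$ we take $\Omega=U^\delta$ and use Lemma \ref{lem:cusp} for the remaining $g$. This proves the first bound in \eqref{eq:two}.

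For the second, write $\Lambda=\gamma\Lambda_0$, where $\Lambda_0$ belongs to a fixed finite set and $\gamma\in\GL_2(K)$ has totally positive determinant. Let $\gamma_0\in\SL_2(K_\infty)$ be a $K_\infty^\times$-multiple of $\gamma$, so that $\cE(g;\Lambda,U)=\cE(g\gamma_0;\Lambda_0,U)$. We apply Theorem \ref{thm:EMV} with
\[ \mathbf G=\SL_2(K_\infty),\quad\mathbf H=\SL_2(\R),\quad\Gamma=\SL(\Lambda_0),\quad y=\gamma_0\Gamma. \]
The orbit $\mathbf Hy$ has volume $V_\Lambda$. The function $\cE(\cdot\,;\Lambda_0,U)$ has Sobolev norm $O((U+U^{-1})^A)$. Unfolding at each cusp shows that its integral over $\mathbf G/\Gamma$ is a multiple of $\int\phi^*$, and hence zero.

The Lie algebra of an intermediate group $\mathbf S$ is $\mf{sl}_2(\R)\otimes\mathcal B$ for some $\R$-subalgebra $\mathcal B\subset K_\infty$, because the adjoint representation of $\mathbf H$ is absolutely irreducible. If $\mathbf Sy$ is closed and has finite volume, then $\SL_2(\mathcal B)\cap\SL(\Lambda)$ is Zariski dense in $\SL_2(\mathcal B)$ by Borel's density theorem. Taking traces, we see that $\mathcal B$ is spanned by the field $\mathcal B\cap K$. Since $K$ has prime degree, $\mathcal B$ is $\R$ or $K_\infty$. Taking for $V$ a small multiple of $V_\Lambda$ excludes the first case, and gives the second bound in \eqref{eq:two}. If this $V$ is less than $V_0$, the bound is trivial.
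\end{proof}

\section{Proof of Theorems \ref{thm:count} and \ref{thm:zeta}}

Let $w(a,b,x)$ be a smooth function on $\R^2\times X(\R)$, supported in $|a|,|b|\le1$. For real $n,m$ we put
\[ N:=e^n,\quad L:=e^m,\quad B:=N^{1/2}L^{3/2},\quad U:=N^{1/2}L^{-5/2},\quad\kappa:=(N/L)^{1/2}, \]
so that
\[ B=N^2\kappa^{-3}=UL^4\qquad\text{and}\qquad U=\kappa^5N^{-2}. \]
We shall study the normalised sum
\[ \cN_w(n,m):=\frac1B\sum_{x\in X^\circ}w\big(\hn(x)-n,\ \hm(x)-m,\ x\big). \]
It vanishes unless $N,L\gg1$, which we assume from now on. Our aim is to prove the three bounds
\begin{align}
\cN_w(n,m)&\ll B^\eps\sup|w|, \label{eq:A}\\
\cN_w(n,m)&\ll\|w\|B^\eps U^\delta &&\text{if } U\le1 \text{ and } \int w\,e^{3b/2}\,db\equiv0, \label{eq:B}\\
\cN_w(n,m)&\ll\|w\|B^{-\delta}(1+U^{-1}) &&\text{if } \int w\,e^{a/2}\,da\equiv0. \label{eq:C}
\end{align}

Let us first deduce the theorems from them. The convergence of $Z(s)$ for $\Re s>1$ follows from \eqref{eq:A}. If both integrals vanish, we use \eqref{eq:B} for $U\le B^{-\delta/2}$ and \eqref{eq:C} otherwise, and obtain
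\begin{equation}\label{eq:both}
\cN_w(n,m)\ll\|w\|B^{-\delta}.
\end{equation}
Fix a smooth function $w_0(a,b)$ with support in $[-1,1]^2$ and integral one, and put
\[ w_s(a,b,x):=w_0(a,b)\,e^{-s(a+3b)/2}\,\omega(x)^{-s},\qquad w_s^*:=\big(\partial_a+\tfrac12\big)\big(\partial_b+\tfrac32\big)w_s. \]
Both integrals vanish for $w_s^*$. The factor $\omega^{-s}$ is only Lipschitz, so we mollify it at the scale of a small negative power of $B$ and bound the error by \eqref{eq:A}. Then \eqref{eq:both} gives $\cN_{w_s^*}(n,m)\ll(1+|s|)^AB^{-\delta}$ in any fixed vertical strip. For $\Re s>1$, integration by parts in $a$ and $b$ shows that
\begin{equation}\label{eq:zeta}
\tfrac34(s-1)^2Z(s)=\iint B^{1-s}\,\cN_{w_s^*}(n,m)\,dn\,dm.
\end{equation}
The right-hand side is holomorphic and of polynomial growth for $\Re s>1-\delta$. This proves Theorem \ref{thm:zeta}, except for the value at $s=1$, which is computed in \S\ref{sec:main}.

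Theorem \ref{thm:count} then follows from the standard Tauberian theorem \cite[Th\'eor\`eme A.1]{CLT}. For a Dirichlet series with non-negative coefficients and with the properties listed in Theorem \ref{thm:zeta}, it gives the summatory function as $cB\log B+c'B+O(B^{1-\delta'})$, with $\delta'>0$ depending only on $\delta$ and on the order of growth.

\subsection{Use of Poisson summation}

In this subsection and the next, we also allow $N$ and $\kappa$ to be arbitrary positive numbers. For a function $\Phi$ on $\A_K^2$, and with $C:=N^{1/5}$, define
\[ I(\Phi;N,\kappa):=\kappa^2\int_{\A_K^1/K^\times}\int_{W(\A)/W}\sum_{(c,d)\in K^2}\Phi\Big(\frac{tc}C,\ \frac{\kappa t(d+uc)}C\Big)\,du\,d^\times t. \]
Let $\psi$ be the standard character of $\A_K/K$. For a Schwartz--Bruhat function $\Phi$ put
\[ \widehat\Phi(c,d):=\iint\Phi(c',d')\,\psi(cd'-dc')\,dc'\,dd'. \]
For $g\in\GL_2(\A_K)$, Poisson summation on $K^2$ reads
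\[ \sum_z\Phi(gz)=|\det g|^{-1}\sum_z\widehat\Phi\big((\det g)^{-1}gz\big). \]
In our case $\det g=\kappa t^2C^{-2}$, which has norm $U=\kappa^5N^{-2}$. After replacing $t$ by $t^{-1}$ we obtain the basic identity
\begin{equation}\label{eq:duality}
I(\Phi;N,\kappa)=U^{-1}I(\widehat\Phi;NU,\kappa).
\end{equation}

We split the sum over $(c,d)$ and write
\[ I=I_\infty+I_0+\sum_{x\in X(\Q)}I_x. \]
Here $I_\infty$ contains the terms with $c=0$, the part $I_0$ those with $c\neq0$ and $\pi(d/c)=0$, and $I_x$ those for which $\pi(d/c)$ represents $x$. Unfolding and rescaling $u$ give
\begin{align}
I_0(\Phi;N,\kappa)&=\int_{|t|=1/N}\int_{W(\A)}\Phi(t,tu)\,du\,d^\times t, \label{eq:I0}\\
I_x(\Phi;N,\kappa)&=\int_{|t|=1/N}\int_{|\lambda|=\kappa}\int_{\pi(\xi)=\lambda\bx}\Phi(t,t\xi)\,du\,d^\times\lambda\,d^\times t. \label{eq:Ix}
\end{align}
In these formulas $t$ and $\lambda$ are ideles of $K$ and $\Q$. In \eqref{eq:Ix}, the vector $\bx\in\Q^3$ represents $x$, and we have assumed that $\Phi$ is invariant under multiplication of $d$ by $\widehat\Z^\times$. Thus $I_x$ is an integral over part of an orbit of $\cG(\A)$.

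We now choose $\Phi$ so as to produce $\cN_w$. Write $\|\cdot\|_S:=\prod_{v\in S}\|\cdot\|_v$, and for $z\in\cP(\Q_S)$ put
\[ a(z):=\log\frac{\|\bx(z)\|_S^3}{\|f(z)\|_S},\qquad b(z):=\log\frac{\|f(z)\|_S}{\|\bx(z)\|_S}. \]
The action of $(t,\lambda,u)$ adds $\log|t|$ to $a(z)$, and $\log|t|+2\log|\lambda|$ to $b(z)$. Let $\cG^1\subset\cG(\Q_S)$ be the subgroup on which $|t|=|\lambda|=1$.

By Lemma \ref{lem:torsor} and the compactness of $X(\Q_S)$, there is a smooth, compactly supported function $\chi_0\ge0$ on $\cP(\Q_S)$ with $\int_{\cG(\Q_S)}\chi_0(gz)\,dg=1$ for all $z$. We take it invariant under multiplication of $d$ by $\Z_p^\times$ for the primes $p\in S$, and set
\[ \chi(c,d):=5\int_0^\infty\!\!\int_0^\infty\chi_0(\nu c,\nu\mu d)\,\mu^2\,\frac{d\nu}\nu\,\frac{d\mu}\mu. \]
Then
\begin{equation}\label{eq:chi}
\int_{\cG^1}\chi(gz)\,dg=1\qquad\text{and}\qquad\chi(c,\mu d)=\mu^{-2}\chi(c,d)\quad\text{for }\mu>0.
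\end{equation}
The function
\[ \Phi_S(z):=\chi(z)\,w\big(a(z),b(z),[f(z)]\big) \]
is smooth and is supported in a fixed compact subset of $\cP(\Q_S)$. It does not depend on $n$ or $m$, and its level at the finite places does not depend on $w$. For squarefree $q$ without prime factors in $S$, let $\Phi^{(q)}$ be the product of $\Phi_S$ with the indicator function of
\[ \Big\{z\in\prod_{p\notin S}\OO_p^2\ :\ q\mid f(z)\Big\}. \]

Let $z=(t,t\xi)$ be a point in the domain of \eqref{eq:Ix} which is integral outside $S$, and put $\gcd f(z):=\prod_{p\notin S}\|f(z)\|_p^{-1}$. By the product formula,
\begin{equation}\label{eq:gcd}
\|f(z)\|_S=\gcd f(z)\cdot H_4(x)/B.
\end{equation}
If $\gcd f(z)=1$, then $z\in\cP(\Z_p)$ for all $p\notin S$, and in the same way $\|\bx(z)\|_S=H_2(x)\kappa/N$. For $x\in X^\circ$ this means that $a(z)=\hn(x)-n$ and $b(z)=\hm(x)-m$. The integral over these $z$ is thus $w(\hn(x)-n,\hm(x)-m,x)$, by \eqref{eq:chi}. M\"obius inversion now gives
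\begin{equation}\label{eq:sieve}
B\,\cN_w(n,m)=\sum_{x\in X^\circ}\sum_q\mu(q)\,I_x(\Phi^{(q)};N,\kappa).
\end{equation}
Note also that $I_\infty(\Phi^{(q)})=I_0(\Phi^{(q)})=0$, by the first assertion of Lemma \ref{lem:torsor}.

\subsection{Treatment of the dual sum}

Let $\Phi_0$ be the indicator function of the set on which $|c_i|_v,|d_i|_v\le1$ for all $i$ and $v$.

\begin{lemma}\label{lem:orbit}
Let $\sigma>1/2$ be fixed. For all $N,\kappa>0$ and all $x\in X(\Q)$,
\begin{equation}\label{eq:orbit1}
I_x(\Phi_0;N,\kappa)\ll\Big(\frac{N^2\kappa^{-3}}{H_4(x)}\Big)^\sigma H_2(x)^\eps.
\end{equation}
Furthermore,
\begin{equation}\label{eq:orbit2}
\sum_{x\in E(\Q)}I_x(\Phi_0;N,\kappa)\ll N^{1+2\eps}\kappa^{-1-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
By its definition, $\kappa^{-2}I_x(\Phi_0)$ is increasing in $C$ and in $C/\kappa$. We can therefore bound it by its Mellin transform in $N$ and $\kappa$. By \eqref{eq:Ix} this gives
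\[ I_x(\Phi_0;N,\kappa)\ll N^\beta\kappa^{-\alpha}\prod_vZ_v,\qquad Z_v:=\iint\!\!\int_{\pi(\xi)=\lambda\bx}\Phi_0(t,t\xi)\,|t|^\beta|\lambda|^\alpha\,du\,d^\times\lambda\,d^\times t, \]
where $Z_v$ is an integral over $\Q_v$-points and $\bx\in\Z^3$ is primitive. We shall take $(\alpha,\beta)=(3\sigma,2\sigma)$ for \eqref{eq:orbit1}, and $(\alpha,\beta)=(1+\eps,1+2\eps)$ for \eqref{eq:orbit2}.

Split the integral according to the sizes $r_i:=|t_i|_v$, dyadically if $v=\infty$, and number the conjugates so that $r_1\le\dots\le r_5\le1$. On the support we have $|\xi_i|_v\le r_i^{-1}$. Since $\lambda\bx=\sum_i\xi_iP_i$, it follows that
\begin{equation}\label{eq:three}
|\lambda|\,\|\bx\|\ll r_1^{-1},\qquad|\lambda|\,\|\bx\wedge P_1\|\ll r_2^{-1},\qquad|\lambda|\,|\det(\bx,P_1,P_2)|\ll r_3^{-1}.
\end{equation}
Using the coordinates $u_4,u_5$ on $W$, we also see that the integral over $u$ is
\begin{equation}\label{eq:fibre}
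\ll(r_4r_5)^{-1}.
\end{equation}
For $v\notin S$ all these implied constants are equal to one. For $v=p$ there are $O(1+j^4)$ choices of the $r_i$ with $r_1=p^{-j}$, and similarly at infinity.

Let $p\notin S$ be a prime not dividing the non-zero integer $\prod_{i<j}\det(\bx,P_i,P_j)^2$. Then $|\lambda|\le r_3^{-1}$, and for both choices of the exponents
\[ Z_p\le\zeta_p(\alpha)\sum_r(r_1r_2)^\beta r_3^{\beta-\alpha}(r_4r_5)^{\beta-1}\le\zeta_p(\alpha)\sum_rr_1^\beta=1+O\big(p^{-\min(\alpha,\beta)}\big). \]
The product over these primes is bounded, and at each of them $\|F(\bx)\|_p=1$. At the remaining places we may lose a constant factor each, at a total cost of an arbitrarily small power of $H_2(x)$.

For the first choice of exponents, \eqref{eq:nv} and \eqref{eq:three} give
\[ (|\lambda|\,\|\bx\|)^{3\sigma}\ll r_1^{-2\sigma+\eps}\big(e^{n_v(x)}/r_2\big)^{\sigma+\eps}. \]
Since $(r_4r_5)^{-1}|t|^{2\sigma}\ll(r_1r_2)^{2\sigma}$, we obtain
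\[ Z_v\ll\|\bx\|_v^{-3\sigma}e^{(\sigma+\eps)n_v(x)}\sum_rr_1^\eps\ll\|F(\bx)\|_v^{-\sigma}e^{\eps n_v(x)}. \]
As $\sum_vn_v(x)\le3\log H_2(x)$, this proves \eqref{eq:orbit1}.

For the second choice, the first inequality in \eqref{eq:three} gives $Z_v\ll\|\bx\|_v^{-\alpha}\sum_rr_1^\eps$. Hence $\prod_vZ_v\ll H_2(x)^{-1-\eps/2}$. This is summable over the rational points of a conic, and \eqref{eq:orbit2} follows.
\end{proof}

The lemma applies to other test functions as well. A dilation of $\Phi$ by a rational number does not change $I_x$, and a dilation by a real number only changes $N$. At the finite places, $\widehat\Phi^{(q)}$ is bounded and has denominators dividing $qM_1$, for some fixed $M_1$. At infinity it decays rapidly. Therefore
\[ I_x\big(|\widehat\Phi^{(q)}|;N,\kappa\big)\ll\|w\|\sum_{j\ge0}2^{-Aj}I_x\big(\Phi_0;(2^jqM_1)^5N,\kappa\big). \]
It follows that for $\sigma\le6$ the lemma holds for $\widehat\Phi^{(q)}$ with an extra factor $q^A\|w\|$. In the same way it holds for $|\Phi^{(q)}|$ with an extra factor $\|w\|$.

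\begin{lemma}\label{lem:zero}
For all $N,\kappa>0$ we have $I_0(\widehat\Phi^{(q)};N,\kappa)\ll q^A\|w\|N^{2/3}$.
\end{lemma}

\begin{proof}
By \eqref{eq:I0}, the Mellin transform of the left-hand side is
\[ \int_{\A_K^\times}\int_{W(\A)}\widehat\Phi^{(q)}(t,tu)\,|t|^s\,du\,d^\times t=Y_S(s)\prod_{p\notin S}Y_p(s), \]
say. Let $\Re s\ge2/3$, and let $r_i$ be as in the previous proof. We have
\[ (r_4r_5)^{-1}(r_1\cdots r_5)^{2/3}\le(r_1r_4)^{2/3}. \]
By \eqref{eq:fibre}, all the local integrals therefore converge absolutely, and $Y_p(s)\ll p^A$ for $p\mid q$ and bounded $\Re s$. For $p\nmid q$, the integral over $u$ equals one whenever $r_4=1$, and so
\[ Y_p(s)=\zeta_{K,p}(s)\big(1+O(p^{-4/3})\big). \]
Integration by parts with respect to the real scaling of $t$ shows that $Y_S(s)$ decays like a large negative power of $|s|$ on vertical lines.

The only possible pole is thus that of $\zeta_K(s)$ at $s=1$. For each $u\in W(\Q_S)$, Fourier inversion gives
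\[ \int_{K_S}\widehat\Phi_S(t,tu)\,dt=\int_{K_S}\Phi_S(t,tu)\,dt. \]
This is zero, because $f(t,tu)=0$. Hence $Y_S(1)=0$, and we may move the line of integration in the inverse Mellin transform to $\Re s=2/3$.
\end{proof}

We return to the values of $N$ and $\kappa$ determined by $n$ and $m$. Let $\sigma_0\le5$ be the abscissa of convergence of $Z(s)$, and let $\max(\sigma_0,1)<\sigma\le6$. Assume that $U\le1$. We estimate the parts of the right-hand side of \eqref{eq:duality} for $\Phi=\Phi^{(q)}$, omitting the factor $q^A\|w\|B^\eps$.
\begin{itemize}
\item The points $x\in X^\circ$ contribute $\ll U^{-1}(BU^2)^\sigma\le B^\sigma U$, by \eqref{eq:orbit1}.
\item The points $x\in E(\Q)$ contribute $\ll N/\kappa=B/L$, by \eqref{eq:orbit2}.
\item The part $I_0$ contributes $\ll U^{-1}(NU)^{2/3}=BL^{-2/3}$, by Lemma \ref{lem:zero}.
\end{itemize}
Since $\kappa^2/U=B$, the part $I_\infty$ contributes exactly $BJ(q)$, where
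\begin{equation}\label{eq:J}
J(q):=\int_{\A_K^1/K^\times}\sum_{d\in K}\widehat\Phi^{(q)}(0,Ctd)\,d^\times t=\varrho\int\Phi^{(q)}+O\big(q^A\|w\|N^{-1}\big).
\end{equation}
Altogether we have shown that, for $U\le1$,
\begin{equation}\label{eq:dual}
I(\Phi^{(q)};N,\kappa)=BJ(q)+O\Big(q^A\|w\|B^{1+\eps}\big(B^{\sigma-1}U+L^{-2/3}\big)\Big).
\end{equation}

\subsection{Upper bounds}

The quintic surface supplies a bound which is useful when $U$ is not small. Write $m_S(x):=\sum_{v\in S}m_v(x)$, and put
\[ T:=e^{(n+5m)/2}=BL=UL^5. \]

\begin{lemma}\label{lem:upper}
Let $R\ge1$. The number of $x\in X^\circ$ with $|\hn(x)-n|\le1$, $|\hm(x)-m|\le1$ and $e^{m_S(x)}\gg R$ is
\[ \ll B^{1+\eps}(1+U^{-1})R^{-1}. \]
\end{lemma}

\begin{proof}
To each $x$ we attach an idele $\nu$ of $\Q$, whose components are non-negative powers of $p$, or of $1/2$ at infinity. We require that $|\nu_v|_v\asymp e^{-m_v(x)}$, with equality for $v\notin S$. Then $|\nu|\asymp L^{-1}$. The components outside $S$ are determined by a positive integer of size $O(L/R)$, so there are $O(B^\eps L/R)$ possibilities for $\nu$. Fix one of them, and define $g_\nu\in\GL_2(\A_K)$ by
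\[ g_\nu(z',z''):=\big((z'-\vartheta z'')/\nu,\ z''\big). \]

Let $\xi=[z]\in\cR(\Q)$ lie above $x$. The map $\cR\to Y$ is smooth, and its fibres are single orbits. At each place there is therefore some $g_v\in\PGL_2(\Q_v)$ for which $\Delta_v(g_v\xi)\ll1$ and $g_v\xi$ lies within $O(|\nu_v|_v)$ of $\vartheta$. Outside $S$ both implied constants can be taken to be one. These properties persist when $g_v$ is multiplied on the left by an element within $|\nu_v|_v$ of the identity. So they hold on a subset of $\PGL_2(\A)$ of measure $\gg L^{-3}$.

On this subset we have $\|(g_\nu gz)_i\|_v\ll\|(gz)_i\|_v$ for all $i$ and $v$, again with constant one outside $S$. Since $|\det g_\nu|\asymp L^5$, it follows from \eqref{eq:H5} and \eqref{eq:hH5} that
\[ h(g_\nu g,\xi)\ll L^{-5}h(g,\xi)\ll L^{-5}T=U. \]
By unfolding and Lemma \ref{lem:packing}, the number of $x$ belonging to $\nu$ is thus
\[ \ll L^3\int_{\PGL_2(\A)/\PGL_2(\Q)}\#\{\xi:h(g_\nu g,\xi)\ll U\}\,dg\ll L^3(1+U). \]
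The lemma follows, since $L^4(1+U)=B(1+U^{-1})$.
\end{proof}

We can now prove \eqref{eq:A}. Fix $w\ge0$ which is at least one for $|a|,|b|\le1/2$. Then $B\,\cN_w\le I(\Phi^{(1)};N,\kappa)$ by positivity. For $U\le1$, the estimates \eqref{eq:J} and \eqref{eq:dual}, together with Lemma \ref{lem:upper} for $R=1$, give
\[ B\,\cN_w(n,m)\ll B^\eps\min\big(B+B^\sigma U,\ BU^{-1}\big)\ll B^{(1+\sigma)/2+\eps}. \]
For $U\ge1$ the same bound follows from Lemma \ref{lem:upper} alone. Summing over integers $n$ and $m$, we find that $\sigma_0\le(1+\sigma)/2$ for every admissible $\sigma$. This forces $\sigma_0\le1$. In other words,
\begin{equation}\label{eq:linear}
\#\{x\in X^\circ:H_4(x)\le B\}\ll B^{1+\eps},
\end{equation}
which implies \eqref{eq:A}. From now on we may take $\sigma=1+\eps$ in \eqref{eq:dual}.

\subsection{Removal of the coprimality condition}

Let $U\le1$ and $R\ge1$. On the support of $\Phi_S$ we have $\|f(z)\|_S\asymp1$, and so $\gcd f(z)\asymp B/H_4(x)$ by \eqref{eq:gcd}. The terms of \eqref{eq:sieve} with $q>R$ therefore have $H_4(x)\ll B/R$, and each $z$ occurs for $O(B^\eps)$ values of $q$. By \eqref{eq:orbit1} and \eqref{eq:linear}, these terms contribute
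\[ \ll\|w\|B^\eps\sum_{H_4(x)\ll B/R}\Big(\frac B{H_4(x)}\Big)^{3/4}\ll\|w\|B^{1+\eps}R^{-1/4}. \]
For each $q\le R$ we add the points of $E(\Q)$ to the sum over $x$, which costs $O(\|w\|B^{1+\eps}/L)$ by \eqref{eq:orbit2}. The sum then becomes $I(\Phi^{(q)};N,\kappa)$, and \eqref{eq:dual} yields
\begin{equation}\label{eq:plane}
\cN_w(n,m)=\sum_{q\le R}\mu(q)J(q)+O\Big(\|w\|B^\eps\big(R^{-1/4}+R^A(U+L^{-2/3})\big)\Big).
\end{equation}

Now assume that $\int w\,e^{3b/2}\,db\equiv0$. By \eqref{eq:chi}, for every $z=(c,d)\in\cP(\Q_S)$,
\[ \int_0^\infty\Phi_S(c,\mu d)\,\mu^5\,\frac{d\mu}\mu=\chi(z)\int_0^\infty w\big(a(z),\,b(z)+2\log\mu,\,[f(z)]\big)\,\mu^3\,\frac{d\mu}\mu=0. \]
Using polar coordinates on $K_\infty$, we conclude that $\int\Phi^{(q)}(c,d)\,dd=0$ for all $c$. Hence $\widehat\Phi^{(q)}(0,\cdot)=0$, and $J(q)=0$. Since $N\gg1$, we have $L^{-2/3}\ll U^{4/15}$. The choice $R=U^{-\delta}$ in \eqref{eq:plane} now proves \eqref{eq:B}.

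\subsection{Use of equidistribution}

We turn to \eqref{eq:C}. We may assume that $\|w\|=1$ and that $B$ is large. Let $R\geq 1$ be a small power of $B$, to be chosen at the end. Fix a smooth function $\eta:\R\to[0,1]$ which is one on $(-\infty,0]$ and zero on $[1,\infty)$, and put
\[ \eta_R(x):=\prod_{v\in S}\eta\big(m_v(x)-\log R\big). \]
By Lemma \ref{lem:upper}, inserting $\eta_R(x)$ into the sum $B\,\cN_w$ changes it by
\begin{equation}\label{eq:err1}
O\big(B^{1+\eps}(1+U^{-1})R^{-1}\big).
\end{equation}
Call the resulting sum $\Sigma$.

We normalise the Haar measures so that each $\PGL_2(\Z_p)$ has volume one. For $v\in S$ choose a smooth, compactly supported function $\chi_v\ge0$ on $\cR(\Q_v)$ with
\[ \int_{\PGL_2(\Q_v)}\chi_v(g\xi)\,dg=1\qquad\text{for all }\xi, \]
and take it $\PGL_2(\Z_p)$-invariant if $v=p$. For $p\notin S$, the indicator function of $\cR(\Z_p)$ has the same properties.

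Let $\xi\in\cR(\Q)$ lie above $x\in X^\circ$. Put $\Delta(\xi):=\prod_{p\notin S}\Delta_p(\xi)$. Let $k(\xi)$ be the largest integer $k$, without prime factors in $S$, for which $\xi\bmod k$ lies in the $\PGL_2(\Z/k\Z)$-orbit of $\vartheta$. Then $k(\xi)$ divides $\prod_{p\notin S}e^{m_p(x)}$, with equality if $\Delta(\xi)=1$.

For an integer $k\ge1$, a point $\xi\in\cR(\Q_S)$ with image $x$, and $h>0$, define
\[ \phi_k(\xi,h):=\eta_R(x)\,w(a,b,x)\prod_{v\in S}\chi_v(\xi_v), \]
where
\[ b:=\log k+m_S(x)-m,\qquad a:=2\log h-5b-2\ell(x)-2\sum_{v\in S}\log\Delta_v(\xi_v). \]
This function has the following properties.
\begin{itemize}
\item It vanishes unless $h\asymp1$ and $k\,e^{m_S(x)}\asymp L$. In particular, $LR^{-A}\ll k\ll L$.
\item Its support stays at distance $\gg R^{-1}$ from $y_0$ at each place in $S$, and $Y\dashrightarrow X$ is a morphism away from $y_0$. Hence its $C^A$-norm and its level $M_0$ at the finite places of $S$ are bounded by a fixed power of $R$.
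\item By the hypothesis in \eqref{eq:C}, we have $\int_0^\infty\phi_k(\xi,h)\,dh=0$.
\end{itemize}

We insert the product of the local cut-off functions into $\Sigma$, and fold the integral over $\PGL_2(\A)$. Since $\Q$ has class number one, \eqref{eq:H5} and \eqref{eq:hH5} give
\[ \Sigma=\int_{\SL_2(\R)/\SL_2(\Z)}\sum_{\substack{\xi\in\cR(\Q)\\\Delta(\xi)=1}}\phi_{k(\xi)}\Big(g\xi,\frac{h(g,\xi)}T\Big)\,dg. \]
Here $g$ acts on the real component only, and $dg$ is suitably normalised. By M\"obius inversion,
\begin{equation}\label{eq:Sigma}
\Sigma=\sum_{k,q,r}\mu(q)\mu(r)\int_{\SL_2(\R)/\SL_2(\Z)}\sum_{\substack{\xi\in\cR(\Q)\\q\mid\Delta(\xi),\ kr\mid k(\xi)}}\phi_k\Big(g\xi,\frac{h(g,\xi)}T\Big)\,dg.
\end{equation}

Consider first the terms with $qr>R$. In any non-zero term we have $H_5(x)\asymp T/\Delta(\xi)$ and $e^{\hm(x)}\gg Lr$, so that
\[ H_4(x)\ll\frac B{r\Delta(\xi)}\le\frac B{qr}. \]
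Each $\xi$ occurs for $O(B^\eps)$ triples $(k,q,r)$. Unfolding again, we bound the contribution of these terms by
\begin{equation}\label{eq:tail}
B^\eps\sum_{H_4(x)\ll B/R}\Big(\frac B{H_4(x)}\Big)^{1/2}\prod_{p\notin S}\int_{\PGL_2(\Q_p)}\Delta_p(g\xi_x)^{-1/2}\,dg,
\end{equation}
where $\xi_x$ is any point above $x$.

In the local integral we may assume that $\xi=\xi_x$ lies in $\cR(\Z_p)$. The cosets $\PGL_2(\Z_p)g$ correspond to the points $\zeta\in\PP^1(\Z/p^j\Z)$, for $j\ge0$. If $l_i\le j$ is maximal with $\xi_i\equiv\zeta\bmod p^{l_i}$, then
\[ \Delta_p(g\xi)=p^{5j-2(l_1+\dots+l_5)}. \]
At most two of the $l_i$ are positive. Given $j$ and $l:=\max_il_i$, there are $O(p^{j-l})$ points $\zeta$, and for these $\Delta_p(g\xi)\ge p^{5(j-l)+l}$. The local integral is therefore $O(1)$. If $x$ does not reduce modulo $p$ to a point on a line of $Y$, then at most one $l_i$ is positive. In that case $\Delta_p(g\xi)=p^{5(j-l)+3l}$, and the integral is $1+O(p^{-3/2})$. The product of the other primes is at most a fixed power of $B$. By \eqref{eq:linear}, the expression \eqref{eq:tail} is thus
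\begin{equation}\label{eq:err2}
O\big(B^{1+\eps}R^{-1/2}\big).
\end{equation}

Now fix $k,q,r$ with $qr\le R$, and let $M\ll kR^A$ be the least common multiple of $kr$, $q$ and $M_0$. The conditions on $\xi$ in \eqref{eq:Sigma}, and the dependence of $\phi_k$ on the finite places, involve only the class of $\xi$ in $\PP^1(\OO/M\OO)$. They are invariant under $\SL_2(\Z)$. Modulo $kr$ the class lies in the orbit of $\vartheta$, so only $O(k^3R^A)$ classes $[z_0]$ occur. Up to a constant factor, the integral in \eqref{eq:Sigma} is the sum over these classes of the mean value, over $\SL_2(\R)/\Gamma(M)$, of
\begin{equation}\label{eq:class}
\sum_{\xi\equiv[z_0]\bmod M}\phi\Big(g\xi,\frac{h(g,\xi)}T\Big).
\end{equation}
Here $\phi$ depends on $k$ and $[z_0]$. It satisfies the hypothesis of Lemma \ref{lem:eisenstein}, and $\|\phi\|\ll R^A$.

Let $\Lambda:=\OO z_0+M\OO^2$, and for squarefree $\mf d\mid M$ put $\Lambda_{\mf d}:=\Lambda\cap\mf d\OO^2$. This lattice has index $M^5\Nm\mf d$ in $\OO^2$. At a prime $\mf p\mid M$, the primitive vectors representing the class $[z_0]$ are exactly those of $\Lambda\setminus\Lambda_{\mf p}$. Moreover, each non-zero vector of a lattice is primitive in exactly one of its multiples by a non-negative power of $\mf p$. Hence \eqref{eq:class} equals
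\begin{equation}\label{eq:lattices}
\sum_{\mf d\mid M}\sum_{\mf a\mid M^\infty}\mu(\mf d)\,\cE\Big(g;\Lambda_{\mf d},\frac{U'}{\Nm(\mf a^2\mf d)}\Big),\qquad\text{where } U':=\frac T{M^5}\ll R^AU.
\end{equation}

To apply Lemma \ref{lem:eisenstein}, we need to know that the orbits are large. Let $p\mid k$ and $p^j\,\|\,M$. Over an unramified extension of $\Q_p$, the lattice $\Lambda$ splits into five lattices. They correspond to five points of the projective line modulo $p^j$, which are distinct modulo $p$. An element of $\SL_2(\Q_p)$ that fixes $\Lambda$ fixes each of the five lattices, and hence also their sum, which is the standard lattice. So it lies in $\SL_2(\Z_p)$. As it fixes three points that are distinct modulo $p$, it is congruent to $\pm1$ modulo $p^j$. The local stabiliser thus has index at least $p^j$ in $\SL_2(\Z_p)$, and we conclude that $V_\Lambda\gg k$.

The group $\Gamma_{\Lambda_{\mf d}}$ permutes the lattices that contain $\Lambda_{\mf d}$ with index $\Nm\mf d$. There are at most $\Nm\mf d^A$ of them, and $\Lambda$ is one. It follows that
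\[ V_{\Lambda_{\mf d}}\gg\max\big(1,\,k\Nm\mf d^{-A}\big)\ge k^{1/(2A)}\Nm\mf d^{-1/2}. \]
By Lemma \ref{lem:eisenstein}, the mean value of \eqref{eq:lattices} is therefore
\[ \ll R^Ak^{-\delta}(1+U')^{1-\delta}\sum_{\mf d\mid M}\sum_{\mf a\mid M^\infty}\Nm(\mf a\mf d)^{-\delta}\ll R^AB^\eps k^{-\delta}(1+U)^{1-\delta}. \]
Summing over the classes and over $k,q,r$, we find that the terms of \eqref{eq:Sigma} with $qr\le R$ contribute
\begin{equation}\label{eq:err3}
\ll R^AB^\eps L^{4-\delta}(1+U)^{1-\delta}\ll R^AB^{1-\delta/4+\eps}(1+U^{-1}).
\end{equation}
If $R$ is a sufficiently small power of $B$, then \eqref{eq:err1}, \eqref{eq:err2} and \eqref{eq:err3} together give \eqref{eq:C}.

\subsection{The main term}\label{sec:main}

It remains to evaluate \eqref{eq:zeta} at $s=1$. Since $\cN_{w_1^*}=\partial_n\partial_m\cN_{w_1}$ and the integral converges absolutely, we have
\begin{equation}\label{eq:limit}
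\lim_{s\to1}(s-1)^2Z(s)=\tfrac43\lim_{n\to\infty}\cN_{w_1}(n,n).
\end{equation}
For $n=m$ we have $N=L=B^{1/2}$ and $U=B^{-1}$. The zero set of $f$ has codimension two, so $\int\Phi^{(q)}\ll\|w\|q^{-2+\eps}$. For smooth $w$, the formulas \eqref{eq:plane} and \eqref{eq:J} therefore give
\begin{equation}\label{eq:diag}
\cN_w(n,n)=\varrho\int\Phi_S\ \prod_{p\notin S}\operatorname{vol}\cP(\Z_p)+O\big(\|w\|B^{-\delta}\big).
\end{equation}

The local Tamagawa measure attached to $H_4$ is
\[ d\tau_v=\frac{dy_1\,dy_2}{\|F(1,y_1,y_2)\|_v}, \]
and for $H$ we have to replace $\tau_\infty$ by $\omega^{-1}\tau_\infty$. The $L$-function of the geometric Picard group is $\zeta(s)\zeta_K(s)$. Accordingly we put $\mathcal L_p:=\zeta_p(1)\zeta_{K,p}(1)$ and $\mathcal L_\infty:=1$. In the coordinates $z=(t,t\xi)$, with $\pi(\xi)=\lambda(1,y_1,y_2)$, the additive measure on $K_v^2$ is
\[ dz=\mathcal L_v^{-1}|t|^2|\lambda|^3\,dg\,dy_1\,dy_2=\mathcal L_v^{-1}\|f(z)\|_v\,dg\,d\tau_v. \]
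For $p\notin S$ this shows that $\operatorname{vol}\cP(\Z_p)=\mathcal L_p^{-1}\tau_p(X(\Q_p))$.

At the places in $S$ we have $\|f(z)\|_S=e^{(a+3b)/2}$ and $da\,db=2\,d\log|t|\,d\log|\lambda|$. So \eqref{eq:chi} gives
\[ \int\Phi_S=\frac12\prod_{v\in S}\mathcal L_v^{-1}\int_{X(\Q_S)}\iint w(a,b,x)\,e^{(a+3b)/2}\,da\,db\,\prod_{v\in S}d\tau_v. \]
Mollifying as before, and using \eqref{eq:A}, we may pass to the limit in \eqref{eq:diag} also for $w=w_1$. The inner double integral is then $\omega(x)^{-1}$. By \eqref{eq:limit}, the value of $(s-1)^2Z(s)$ at $s=1$ is
\begin{equation}\label{eq:constant}
c=\frac23\,\varrho\int_{X(\R)}\frac{d\tau_\infty}\omega\ \prod_p\frac{\tau_p(X(\Q_p))}{\zeta_p(1)\zeta_{K,p}(1)},
\end{equation}
which is positive.

Apart from the factor $2/3$, this is the Tamagawa number of $X$. The surface is rational over $\Q$, so its Brauer group plays no role. Its effective cone is spanned by $D$ and $E$. These two classes generate a subgroup of index two in the Picard group, and $-K_X=\frac12(D+3E)$. Peyre's effective cone constant is therefore
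\[ \alpha(X)=\frac12\int_0^\infty\!\!\int_0^\infty e^{-(n+3m)/2}\,dn\,dm=\frac23. \]
Thus \eqref{eq:constant} is the constant predicted in \cite{Pey95}, and both theorems are proved.

\end{document}
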